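\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheoremstyle{numfirst}{1\baselineskip}{1\baselineskip}{\slshape}{}{\bfseries}{.}{.5em}{\thmnumber{#2 }\thmname{#1}}
\theoremstyle{numfirst}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\p}{\mathfrak{p}}
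\newcommand{\q}{\mathfrak{q}}
\newcommand{\s}{\mathfrak{s}}
\def\uRep{\underline{\operatorname{Re}}\!\operatorname{p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\lift}{lift}

\begin{document}

\title{Mixed tensors and Deligne's theorem in stable $\infty$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that the derived category of representations of $GL(m|n)$ is the universal rational stable symmetric monoidal $\infty$-category on a dualizable object of rank $(m|n)$. This leads to a derived version of Deligne's theorem on tensor categories: a rigid category generated by a Schur finite object is glued from finitely many categories of $GL(m|n)$-equivariant modules, and its primes are kernels of super fibre functors. We compute the Balmer spectrum and the homological spectrum of the free rigid rational category on one object. In particular we classify the thick tensor ideals in the homotopy category of Deligne's category $\uRep(GL_\delta)$.
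\end{abstract}

\maketitle

\section{Introduction}

In this article we study the mixed tensors $X^{r,s}=X^{\otimes r}\otimes (X^\vee)^{\otimes s}$ of a dualizable object $X$ in a rational stable symmetric monoidal $\infty$-category, together with all complexes that can be built from them. We determine the possible vanishing patterns of these complexes. When $X$ is killed by a Schur functor, we describe the category which it generates in terms of the General Linear Supergroups.

For abelian tensor categories of characteristic zero the picture is complete. By Deligne's theorem \cite{De02} a tensor category over an algebraically closed field in which every object is Schur finite is a category of representations of a supergroup. The universal object of dimension $\delta$ lives in the interpolating category $\uRep(GL_\delta)$ \cite{De07}. The functors from $\uRep(GL_{m-n})$ to the representations of $GL(m|n)$ were analyzed in \cite{CW12}, \cite{BS12} and \cite{He17}. It is shown in \cite{He17} that every projective module is a mixed tensor, and that the Duflo--Serganova functors organize the mixed tensors into a chain of ideals. The kernels of these functors exhaust the nonzero proper ideals of $\uRep(GL_\delta)$ \cite{Com14} \cite{Cou18}, and the resulting universal property of $GL(m|n)$ among abelian categories is due to \cite{EHS20}.

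In the derived setting three new phenomena occur. First, the rank of an object need not be constant, because a Duflo--Serganova functor lowers it from $(m|n)$ to $(m-1|n-1)$. Second, $\uRep(GL_\delta)$ is no longer universal: besides its dimension $t_0$, a dualizable object has higher dimensions $t_i\in\pi_{2i}\map(\one,\one)$. Third, $GL(m|n)$ has cohomology in infinitely many degrees if $mn\neq0$. Iwanari \cite{Iw18} proved a derived Tannaka theorem for objects whose top exterior power is invertible. There the rank is constant and the group is the reductive group $GL(m)$. The free rigid category $\calA$ on one object plays the role of the affine line in tensor triangular geometry. Barthel, Hyslop and Ramzi \cite{BHR26} used free constructions of this kind, together with the semisimplicity of $\uRep(GL_\delta)$ for generic $\delta$, to disprove Balmer's Nerves of Steel conjecture. This conjecture predicted that the homological spectrum always agrees with the Balmer spectrum. To our knowledge the spectrum of $\calA$ has not been determined at integral dimension, where the supergroups appear.

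\subsection{Main results} We work over $\Q$. Let $\calR_{m|n}$ be the category of representations of $GL(m|n)$ as in section \ref{sec:repr}, with standard representation $V$ and unbounded derived $\infty$-category $D(\calR_{m|n})$. Let $Z_{m|n}(X)$ be the Schur functor of the rectangle with $m+1$ rows and $n+1$ columns, and put
\[ Y_{m|n}(X)=Z_{m-1|n}(X)\otimes Z_{m|n-1}(X). \]

\begin{thm}\label{main1} (see \ref{layer}, \ref{universal}) Let $\calE$ be a presentably symmetric monoidal stable $\Q$-linear $\infty$-category. Evaluation at $V$ identifies the space of colimit preserving symmetric monoidal functors $D(\calR_{m|n})\to\calE$ with the space of dualizable objects $X$ such that $Z_{m|n}(X)=0$ and $Y_{m|n}(X)\otimes-$ is conservative.
\end{thm}

For $n=0$ this is the universal property found by Iwanari. The next theorem is our version of Deligne's theorem. A \emph{2-ring} is a small, rigid, idempotent complete, stable $\Q$-linear symmetric monoidal $\infty$-category. A \emph{fibre functor} is an exact tensor functor to 2-periodic complexes over a field, that is, to super vector spaces.

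\begin{thm}\label{main2} (see \ref{points}, \ref{structure}) Let $\calC$ be a 2-ring which is generated by Schur finite objects.
\begin{enumerate}
\item Every prime of $\calC$ is the kernel of a fibre functor, and the homological spectrum of $\calC$ maps bijectively to its Balmer spectrum.
\item If finitely many generators suffice, then $\Ind\calC$ has a finite filtration by localizing ideals whose subquotients are of the form $\Mod_A(D(\calR_{a|b}))$, for commutative algebras $A$ in $D(\calR_{a|b})$.
\end{enumerate}
\end{thm}

Thus the subquotients are the categories of quasi-coherent sheaves on derived quotient stacks $[\Spec A/GL(a|b)]$. By \cite{BHR26} the bijectivity in (1) fails for general 2-rings.

We then drop the finiteness assumption and treat the universal object. The endomorphisms of the unit of $\calA$ form the graded polynomial ring $\Lambda=\Q[t_0,t_1,\ldots]$. For $\delta\in\Z$ put $\p_\delta=(t_0-\delta,t_1,t_2,\ldots)$.

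\begin{thm}\label{main3} (see \ref{spectrum}) The Balmer spectrum of $\calA$ is
\[ \Spc\calA=\Spec^{h}\Lambda\ \sqcup\ \{(m|n)\ |\ m,n\in\N\}, \]
where $\Spec^h$ is the set of homogeneous prime ideals. Its specializations are those of $\Spec^h\Lambda$ together with the chains
\[ (m|n)\rightsquigarrow(m+1|n+1)\rightsquigarrow\cdots\rightsquigarrow\p_{m-n}.\]
Every thick ideal is generated by tensor products of Schur functors of $X$ and cones of homogeneous elements of $\Lambda$. The homological spectrum of $\calA$ maps bijectively to $\Spc\calA$.
\end{thm}

As an application we obtain a thick subcategory theorem for Deligne's category (corollary \ref{deligne}): the nonzero proper thick ideals of $K^b(\uRep(GL_\delta))$ form a single chain, and they consist of the complexes which become exact for $GL(m|n)$. We also classify the localizing ideals of the Schur finite quotients of $\calA$ (corollary \ref{localizing}).

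The splitting argument in section \ref{sec:fibre} is Deligne's, transported to commutative algebras in $\Ind\calC$. For additive categories a related existence theorem for super fibre functors is due to O'Sullivan \cite{OS20}. The idea of realizing homological primes by functors to field-like categories is developed in \cite{BKS19} and \cite{BHR26}. The main step towards theorem \ref{main1} is in section \ref{sec:layers}. There we show that, after killing $Z_{m|n}(X)$ in $\calA$, all higher homotopy groups between the projective mixed tensors vanish. This is false if $\calA$ is replaced by Deligne's category (example \ref{exterior}).

\section{Representations of $GL(m|n)$}\label{sec:repr}

{\it The category $\calR$}. Let $m,n\geq0$ and $G=GL(m|n)$ over $\Q$. We write $\calR=\calR_{m|n}$ for the category of finite-dimensional representations on which $\operatorname{diag}(1_m,-1_n)$ acts by the parity operator. The facts which we quote are usually stated over an algebraically closed field, and they descend to $\Q$.

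The category $\calR$ has enough projectives. They coincide with the injectives and form a tensor ideal. Every projective module is a summand of a finite sum of modules $V^{r,s}$ \cite[Section 5]{He17}. If $P,P'$ are projective and $P\neq0$, the epimorphism $P\otimes P^\vee\otimes P'\to P'$ splits. So $P'$ is a summand of a sum of modules $P\otimes V^{r,s}$. We denote by $D(\calR)$ the derived $\infty$-category of $\Ind\calR$. The projectives of $\calR$ are compact generators of $D(\calR)$.

{\it The forgetful functor}. Let $M_j$ be the weight space of weight $j$ of a module $M$ for the cocharacter $c\mapsto\operatorname{diag}(1_m,c\,1_n)$. It has parity $j$. Therefore $M\mapsto\bigoplus_j\Sigma^jM_j$ extends to a conservative, colimit preserving, symmetric monoidal functor
\[ \omega:D(\calR)\to\Mod_\Q,\qquad \omega(V)=E_{m|n}:=\Q^m\oplus\Sigma\Q^n. \]
Its right adjoint sends $\Q$ to a commutative algebra $\calO$. This is the regular representation, with its weight spaces for the second translation action placed in the corresponding degrees. Hence $\pi_*\omega(\calO)$ is the coordinate ring of $G$, graded so that the off-diagonal blocks of the generic matrix have degrees $1$ and $-1$.

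{\it Schur functors}. We write $S_\lambda$ for the Schur functor of a partition $\lambda$. An object is \emph{Schur finite} if some $S_\lambda$ kills it. A super vector space of dimension $(a|b)$ is killed by $S_\lambda$ if and only if $\lambda_{a+1}>b$ \cite{BR87}. We put $Z_{m|n}(X)=\one$ if $m$ or $n$ is $-1$. Then $Z_{m|n}$ kills the dimension $(a|b)$ if and only if $a\leq m$ and $b\leq n$. Among these dimensions, $(m|n)$ is the only one which is not killed by $Y_{m|n}$.

The module $Y_{m|n}(V)$ is nonzero and projective. Indeed $S_\lambda V$ is typical if $\lambda_m\geq n\geq\lambda_{m+1}$, and $\calR$ is semisimple if $mn=0$.

{\it Deligne's category}. We denote the generator of $\uRep(GL_\delta)$ by $st$. For $\delta=m-n$ let $F_{m|n}:\uRep(GL_\delta)\to\calR_{m|n}$ be the tensor functor with $st\mapsto V$. We use the two fundamental theorems of invariant theory in the following form.

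\begin{thm}\label{fundamental} \cite{CW12} \cite{Cou18} The functor $F_{m|n}$ is full. Its kernel consists of the morphisms which factor through a finite sum of objects $Z_{m|n}(st)\otimes st^{r,s}$.
\end{thm}

{\it Weight diagrams}. Let the ground field be any field $k$ of characteristic zero, and $\delta\in k$. The indecomposable objects $R(\nu)$ of $\uRep(GL_\delta)$ are indexed by bipartitions $\nu=(\nu^L,\nu^R)$, and $R(\tau,\emptyset)=S_\tau(st)$. For $\delta\in\Z$ put
\[ I_\wedge(\nu)=\{\nu^L_i-i+1\ |\ i\geq1\},\qquad I_\vee(\nu)=\{i-\delta-\nu^R_i\ |\ i\geq1\}.\]
An integer is labelled $\wedge$ if it lies only in the first set and $\vee$ if it lies only in the second.

We need the following results of \cite[Sections 6, 7]{CW12}. There is a ring isomorphism $\lift_\delta$ from the split Grothendieck ring at $\delta$ to the one at a generic parameter. The dimension of $\Hom(R(\nu),R(\nu'))$ is the scalar product of $\lift_\delta(\nu)$ and $\lift_\delta(\nu')$, where the bipartitions are orthonormal. We have $\lift_\delta(\nu)=\nu$ if $\delta\notin\Z$, or if no $\vee$ lies to the left of a $\wedge$. The latter holds in particular for $st$ and $st^\vee$. At a generic parameter, multiplication by $st$ adds a box to $\nu^L$ or removes one from $\nu^R$, and symmetrically for $st^\vee$.

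\begin{lem}\label{rectangle} For every $N$ there is a partition $\tau$ with the following property. The indecomposable summands $R,R'$ of the objects $S_\tau(st)\otimes st^{r,s}$ with $r+s\leq N$ satisfy $\Hom(R,R)=k$, and $\Hom(R,R')=0$ if $R\not\cong R'$.
\end{lem}

\begin{proof} For $\delta\notin\Z$ any $\tau$ will do. For $\delta\in\Z$ let $a=2N+|\delta|+1$, and let $\tau$ be the rectangle with $a$ rows and $2a$ columns. Then $I_\wedge(\tau,\emptyset)$ consists of the integers $\leq-a$ and those in $[a+1,2a]$.

At a generic parameter our objects decompose into bipartitions $\nu$ such that $|\nu^R|\leq N$ and $\nu^L$ arises from $\tau$ by adding or removing at most $N$ boxes. Every element of $I_\wedge(\nu)$ is then $\leq N-a$ or $\geq a+1-N$. The set $I_\vee(\nu)$ contains all integers $>N-\delta$, and its elements are $\geq1-\delta-N$. Hence every $\wedge$ is at a vertex $\leq N-a$, and this is to the left of every $\vee$. So $\lift_\delta$ fixes all these $\nu$. Consequently the decomposition at $\delta$ is the generic one, and the claim follows from the formula for $\dim\Hom$.
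\end{proof}

\section{Fibre functors}\label{sec:fibre}

{\it 2-rings}. Let $\calC$ be a 2-ring. We write $\map$ for mapping spectra and $\langle C\rangle$ for the thick tensor ideal generated by $C$. A family of objects \emph{generates} $\calC$ if no smaller thick subcategory closed under tensor products and duals contains it. If $B$ is a commutative algebra in $\Ind\calC$, then $H(B)=\map(\one,B)$ is a rational $E_\infty$-ring. Since $\one$ is compact, a filtered colimit of nonzero algebras is nonzero.

A \emph{periodic field} is an $E_\infty$-ring $K=k[u^{\pm1}]$, where $k$ is a field of characteristic zero and $u$ has degree $2$. A \emph{fibre functor} is an exact symmetric monoidal functor $\calC\to\Perf(K)$. The homotopy category of $\Perf(K)$ is the category of finite-dimensional super vector spaces over $k$. So a fibre functor assigns a \emph{rank} $(a|b)$ to every object. We use the case of height zero of \cite{BSY22}:
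\beg{equation}\label{null}
\text{every nonzero rational $E_\infty$-ring has a map to a periodic field.}
\end{equation}

{\it Spectra}. The Balmer spectrum $\Spc\calC$ is the set of prime thick tensor ideals \cite{Ba05}. The sets $\supp C=\{\calP\ |\ C\notin\calP\}$ form a basis of closed subsets, and $\calP$ specializes to $\calP'$ if and only if $\calP'\subseteq\calP$. As $\calC$ is rigid, every thick tensor ideal is an intersection of primes.

Let $h$ be the Yoneda functor from the homotopy category of $\calC$ to the abelian category of its finitely presented modules. This category has a right exact tensor product. The functor $h$ is faithful, monoidal and homological, the objects $h(C)$ are flat, and every object is the image of a morphism $h(g)$. A \emph{homological prime} is a maximal proper Serre tensor ideal $\calB$. The assignment $\calB\mapsto h^{-1}(\calB)$ is a surjection onto $\Spc\calC$ \cite{Ba20}.

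It is convenient to reformulate this. A \emph{system} is a set of nonzero homotopy classes $f:\one\to C$ which contains the identity and is closed under tensor products. We will often use that $\coev_C\otimes\, C$ is a split monomorphism.

\begin{lem}\label{systems} The assignment $\calB\mapsto\s_\calB=\{f\ |\ \ker h(f)\in\calB\}$ is a bijection from the homological primes to the maximal systems. The prime below a maximal system $\s$ is $\calP(\s)=\{C\ |\ \coev_C\notin\s\}$.
\end{lem}

\begin{proof} By flatness $\s_\calB$ is a system for every proper Serre tensor ideal $\calB$. Let $g:C\to C'$ have the adjoint $g':C\otimes C'^\vee\to\one$. The image of $h(g)$ lies in $\calB$ if and only if $g'$ vanishes modulo $\calB$, that is, if and only if $\one\to\cone(g')$ lies in $\s_\calB$. So $\s_\calB\subseteq\s_{\calB'}$ is equivalent to $\calB\subseteq\calB'$.

Conversely let $\s$ be a system, and let $\calN$ be the class of modules $M$ with $h(f)\otimes M=0$ for some $f\in\s$. It is a proper tensor ideal closed under quotients. By flatness it is closed under subobjects. It is closed under extensions: if $f$ and $f'$ kill the two ends, then $f\otimes f'$ kills the middle term. Finally $f$ kills $\ker h(f)$, again by flatness, so $\s\subseteq\s_\calN$. These two paragraphs show that the maximal elements correspond.

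If $h(C)\in\calB$, then $\coev_C\notin\s_\calB$. If $h(C)\notin\calB$ and $f\in\s_\calB$, then $f\otimes\coev_C^{\otimes j}\otimes\, C$ is a monomorphism with nonzero source modulo $\calB$. So $\s_\calB$ and $\coev_C$ generate a system, and $\coev_C\in\s_\calB$ by maximality.
\end{proof}

\begin{lem}\label{algebra} For every maximal system $\s$ there is a nonzero commutative algebra $B_\s$ in $\Ind\calC$ such that for every nonzero $B_\s$-algebra $B$
\begin{enumerate}
\item $f\otimes B$ is a split monomorphism of $B$-modules for all $f\in\s$;
\item $C\otimes B=0$ if and only if $C\in\calP(\s)$.
\end{enumerate}
\end{lem}

\begin{proof} A morphism $f:\one\to C$ is an element of $\pi_0H(\Sym C)$. Let $B_\s$ be the tensor product of the algebras $(\Sym C)[f^{-1}]$ for $f\in\s$. The multiplication $C\otimes B\to B$ gives (1). A finite subproduct vanishes only if some $(f_1\cdots f_l)^j$ is zero. The map $f_i^{\otimes j}$ is invariant under permutations, so it factors through the summand $\Sym^jC_i$. Hence $(f_1\cdots f_l)^j=0$ would imply $\bigotimes_if_i^{\otimes j}=0$. Thus $B_\s\neq0$.

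If $\coev_C\in\s$, then $C\otimes B\neq0$ by (1). Otherwise maximality gives $\coev_C^{\otimes j}\otimes f=0$ for some $j$ and some $f\in\s$. By (1) the map $\coev_C^{\otimes j}\otimes B$ vanishes. Tensoring with $C$ gives $C\otimes B=0$.
\end{proof}

The following argument is taken from \cite[Section 2]{De02}.

\begin{prop}\label{splitting} Let $B$ be a nonzero commutative algebra in $\Ind\calC$ and $X\in\calC$ with $S_\lambda X\otimes B=0$. Then there is a nonzero $B$-algebra $B'$ such that $X\otimes B'$ is a finite sum of shifts of $B'$.
\end{prop}

\begin{proof} We work in $B$-modules. Let $M$ be dualizable with $\Sym^jM\neq0$ for all $j$. Regard $c=\coev_M$ as an element of $\pi_0H(\Sym(M\oplus M^\vee))$. Its power $c^j$ is the coevaluation of $\Sym^jM$, so it is nonzero. Hence $B_1=\Sym(M\oplus M^\vee)[c^{-1}]$ is nonzero. The two tautological maps $B_1\to M\otimes_BB_1\to B_1$ compose to $c$, so $B_1$ splits off from $M\otimes_BB_1$. If instead all exterior powers of $M$ are nonzero, we apply this to $\Sigma M$ and split off $\Sigma^{-1}B_1$.

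We start with $M=X\otimes B$ and repeat the construction with the complementary summand. After $a+b$ steps we have split off a free module of rank $(a|b)$, which must be killed by $S_\lambda$. So the process stops after less than $|\lambda|$ steps. The remaining summand $M$ is then killed by a symmetric power and by an exterior power. Every large partition has a long row or a long column, so $M^{\otimes j}=0$ for large $j$. As $M$ is dualizable, $M=0$.
\end{proof}

\begin{thm}\label{points} Let $\calP$ be a prime of $\calC$. Assume that $\calC$ is generated by objects $X_i$ such that some Schur functor of each $X_i$ lies in $\calP$. Then $\calP$ is the kernel of a fibre functor $\varphi$. The ranks of the objects $\varphi(C)$ depend only on $\calP$, and $\{f\ |\ \varphi(f)\neq0\}$ is the only maximal system above $\calP$.
\end{thm}

\begin{proof} Let $\s$ be any maximal system above $\calP$. By lemma \ref{algebra}, proposition \ref{splitting} and transfinite induction there is a nonzero $B_\s$-algebra $B$ over which all $X_i$ are finite sums of shifts of $B$. Then $C\mapsto C\otimes B$ takes values in the thick subcategory generated by $B$, which is $\Perf(H(B))$. We compose with a map from $H(B)$ to a periodic field, using \eqref{null}, and obtain a fibre functor $\varphi$. The system $\{f\ |\ \varphi(f)\neq0\}$ contains $\s$, so it is equal to $\s$. By lemma \ref{systems} we get $\ker\varphi=\calP$.

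The rank of $\varphi(C)$ is the smallest $(a|b)$ with $Z_{a|b}(C)\in\calP$. Finally a map $f:\one\to C$ satisfies $\varphi(f)\neq0$ if and only if the total dimension of $\varphi(\cone f)$ is smaller than that of $\varphi(C)$. So $\calP$ determines $\s$.
\end{proof}

\begin{cor}\label{nilpotence} Let $\calC$ be generated by Schur finite objects, and let $f:\one\to C$ and $Y\in\calC$. If $\varphi(f)=0$ for all fibre functors with $\varphi(Y)\neq0$, then $f^{\otimes j}\otimes Y=0$ for some $j$.
\end{cor}

\begin{proof} Otherwise $f$ and $\coev_Y$ generate a system. A maximal system containing it comes from a fibre functor with $\varphi(f)\neq0$ and $\varphi(Y)\neq0$.
\end{proof}

\begin{example} Theorem \ref{points} applies to every prime of the bounded derived category of representations of an affine supergroup in characteristic zero. It also applies to the 2-ring of rational Voevodsky motives generated by the motives of smooth projective curves, since these are Schur finite.
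\end{example}

\section{The free 2-ring on one object}

{\it The category $\calA$}. Let $\mathrm{Cob}$ be the $\infty$-category of oriented $0$-manifolds and their bordisms. Let $\calA$ be the category of compact objects in $\mathrm{Fun}(\mathrm{Cob}^{op},\Mod_\Q)$, with the Day convolution, and let $X\in\calA$ be the positively oriented point. We use the cobordism hypothesis in dimension one \cite{Lu09} \cite{Ha12}. It says that evaluation at $X$ identifies the colimit preserving symmetric monoidal functors $\Ind\calA\to\calE$ with the dualizable objects of $\calE$, for every $\calE$ as in theorem \ref{main1}. The objects $X^{r,s}$ generate $\calA$ as a thick subcategory.

{\it Higher dimensions}. A mapping space of $\mathrm{Cob}$ is the product of a finite set of oriented Brauer diagrams with the free $E_\infty$-space on $BSO(2)$, which records the closed components. Hence $\Lambda=\map(\one,\one)$ is the free rational $E_\infty$-ring on classes $t_i$ of degree $2i$, $i\geq0$. We identify it with the polynomial ring $\Q[t_0,t_1,\ldots]$. The graded morphisms between the $X^{r,s}$ are free $\Lambda$-modules on the diagrams, and a closed loop is evaluated to $t_0$. For a rational $E_\infty$-ring $R$ we have
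\begin{equation}\label{free} \Map(\Lambda,R)\simeq\prod_{i\geq0}\Omega^{\infty+2i}R. \end{equation}
If $R$ has no odd homotopy groups, a map $\Lambda\to R$ is therefore determined by the images of the $t_i$, and the components of \eqref{free} are simply connected.

{\it Residue fields}. For $\p\in\Spec^h\Lambda$ let $\kappa(\p)$ be the graded field of fractions of $\Lambda/\p$, regarded as a differential graded algebra with zero differential. Put $\calA_\p=\calA\otimes_\Lambda\kappa(\p)$. The graded morphisms between the $X^{r,s}$ in $\calA_\p$ are those of $\uRep(GL_{t_0})$ over the field $\kappa(\p)_0$, tensored with $\kappa(\p)$. For $\delta\in\Z$ we have $\kappa(\p_\delta)=\Q$. These morphisms are then concentrated in degree zero, so that
\[ \calA_{\p_\delta}=K^b(\uRep(GL_\delta)). \]
Let $\omega_{m|n}:\calA\to\Perf(\Q)$ be the tensor functor with $X\mapsto E_{m|n}$.

\begin{lem}\label{functors} \begin{enumerate}
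\item Every fibre functor of $\calA$ is of the form $K\otimes\omega_{m|n}$.
\item If $\calA_\p$ has a fibre functor, then $\p=\p_\delta$ for some $\delta\in\Z$. For $m-n=\delta$ the functor $\omega_{m|n}$ extends uniquely to $\calA_{\p_\delta}$, and every fibre functor of $\calA_{\p_\delta}$ is of the form $K\otimes\omega_{m|n}$.
\item If $C\in\calA_{\p_\delta}$ and $\omega_{m+1|n+1}(C)=0$, then $\omega_{m|n}(C)=0$.
\end{enumerate}
\end{lem}

\begin{proof} Every object of $\Perf(K)$ is isomorphic to some $K\otimes E_{m|n}$. This gives (1). The functor $\omega_{m|n}$ sends $t_0$ to $m-n$, and it sends the other $t_i$ to zero for degree reasons. This proves the first statement of (2).

Let $R$ have no odd homotopy groups, and consider a tensor functor $\calA\to\Perf(R)$ which kills $\p_\delta$. An extension to $\calA_{\p_\delta}$ is a path in $\Map(\Lambda,R)$ from the induced map to the composite $\Lambda\to\Q\to R$. By \eqref{free} such a path exists and is unique up to homotopy. This proves the rest of (2).

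For (3) we take $R=\Q[x]$ with $x$ of degree zero, and we send $X$ to the sum of $R\otimes E_{m|n}$ and the cone of $x:R\to R$. The resulting functor on $\calA_{\p_\delta}$ specializes to $\omega_{m+1|n+1}$ at $x=0$ and to $\Q(x)\otimes\omega_{m|n}$ at the generic point. A perfect complex over $\Q[x]$ which is exact at $x=0$ is generically exact.
\end{proof}

Statement (3) is a derived form of the fact that the Duflo--Serganova functor carries the mixed tensors of $GL(m+1|n+1)$ to those of $GL(m|n)$ \cite[Section 7]{He17}.

\begin{prop}\label{generic} Let $\p\in\Spec^h\Lambda$ and $C\in\calA_\p$.
\begin{enumerate}
\item For every $f:\one\to C$ there is a partition $\tau$ such that $S_\tau X\otimes f$ is zero or a split monomorphism.
\item If $C\neq0$, then $S_\tau X\otimes C\neq0$ for all $\tau$.
\item If $C\neq0$, then $S_\tau X\otimes\coev_C$ is a split monomorphism for some $\tau$. In particular $\langle C\rangle$ contains a Schur functor of $X$.
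\end{enumerate}
\end{prop}

\begin{proof} (1) The object $C$ lies in the thick subcategory generated by the $X^{r,s}$ with $r+s\leq N$, for some $N$. Choose $\tau$ as in lemma \ref{rectangle}. The indecomposable summands of the $S_\tau X\otimes X^{r,s}$ have the graded field $\kappa(\p)$ as their endomorphism ring, and there are no maps of any degree between non-isomorphic ones. So the thick subcategory which they generate consists of finite sums of their shifts. It contains $S_\tau X\otimes C$, and $S_\tau X$ is one of the indecomposable summands. The claim follows.

(2) Suppose that $S_\tau X\otimes C=0$. Choose a prime which does not contain $C$. It contains $S_\tau X$, so by theorem \ref{points} it is the kernel of a fibre functor. By lemma \ref{functors} we have $\p=\p_\delta$, and there is $(m|n)$ with $\omega_{m+j|n+j}(C)\neq0$ for all $j\geq0$. For large $j$ this functor does not kill $S_\tau X$ either, a contradiction.

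(3) By (2) the map $S_\tau X\otimes\coev_C$ is never zero. Now apply (1).
\end{proof}

\section{The spectrum}

Let $\calP_{m|n}$ be the kernel of $\omega_{m|n}$, and let $\calP_\p$ be the kernel of $\calA\to\calA_\p$. For a homogeneous $a\in\Lambda$ we have $\cone(a)\notin\calP_\p$ if and only if $a\in\p$, and $\cone(a)\notin\calP_{m|n}$ if and only if $a\in\p_{m-n}$. No $\calP_\p$ contains a Schur functor of $X$, because the group algebra of the symmetric group embeds into the endomorphisms of $X^{\otimes d}$ in $\calA_\p$. So all these ideals are distinct.

\begin{thm}\label{spectrum} \begin{enumerate}
\item The primes of $\calA$ are the $\calP_\p$ for $\p\in\Spec^h\Lambda$ and the $\calP_{m|n}$ for $m,n\in\N$. There is exactly one homological prime above each of them.
\item The inclusions between them are
\begin{align*}
\calP_\q&\subseteq\calP_\p && \text{for }\p\subseteq\q,\\
\calP_{\p_{m-n}}\subseteq\calP_{m+j|n+j}&\subseteq\calP_{m|n} && \text{for } j\geq0.
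\end{align*}
\item The support of any object is a finite union of finite intersections of sets $\supp\cone(a)$ and $\supp Z_{m|n}(X)$. Every thick tensor ideal is generated by tensor products of objects $\cone(a)$ and $Z_{m|n}(X)$.
\end{enumerate}
\end{thm}

\begin{proof} (1) Suppose that a prime contains a Schur functor of $X$. By theorem \ref{points} and lemma \ref{functors} it is some $\calP_{m|n}$, and there is only one maximal system above it.

For $\p\in\Spec^h\Lambda$ let $\s_\p$ be the set of all $f:\one\to C$ such that $T\otimes f$ becomes a split monomorphism in $\calA_\p$ for some tensor product $T$ of Schur functors of $X$. Such a $T$ is nonzero in $\calA_\p$, so $\s_\p$ is a system. By proposition \ref{generic}(3),
\begin{equation}\label{coev} \coev_C\in\s_\p\iff C\notin\calP_\p. \end{equation}

Let $\s$ be a maximal system such that $\calP(\s)$ contains no Schur functor of $X$. We claim that $\s=\s_\p$ for some $\p$. Choose a map from $H(B_\s)$ to a periodic field $K$, and put $B=B_\s\otimes_{H(B_\s)}K$. Since $\one$ is compact we have $H(B)=K$, so $B\neq0$. Let $\p$ be the kernel of $\Lambda\to\pi_*K$. By \eqref{free} the map $\Lambda\to K$ factors through $\kappa(\p)$, so $B$ is an algebra in $\Ind\calA_\p$. Let $f\in\s$, and choose $\tau$ as in proposition \ref{generic}(1). By lemma \ref{algebra} the map $S_\tau X\otimes f\otimes B$ is a split monomorphism with nonzero source. Hence $S_\tau X\otimes f$ is nonzero in $\calA_\p$, and $f\in\s_\p$. The claim follows from the maximality of $\s$.

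Now let $\p$ be arbitrary, and let $\s\supseteq\s_\p$ be maximal. By \eqref{coev} and the claim we have $\s=\s_\q$ for some $\q$, and $\calP_\q\subseteq\calP_\p$. Testing this inclusion on cones gives $\p\subseteq\q$. On the other hand a homogeneous $a\in\Lambda$, regarded as a map from $\one$ to a shift of $\one$, lies in $\s_\p$ if and only if $a\notin\p$. This gives $\q\subseteq\p$. So $\s_\p$ is maximal, and $\calP(\s_\p)=\calP_\p$ by \eqref{coev}. This proves (1).

(2) The inclusions in the second line follow from lemma \ref{functors}. For the first line note that $C\in\calP_\q$ if and only if $M\otimes_\Lambda\kappa(\q)=0$ for all the perfect $\Lambda$-modules $M=\map(X^{r,s},C)$. Such an $M$ is extended from a perfect module $M'$ over a polynomial ring $\Lambda'$ in finitely many of the $t_i$. The graded localization of $\Lambda'$ at $\q'=\q\cap\Lambda'$ is regular, so its residue field is an iterated cone. By Nakayama's lemma $M\otimes_\Lambda\kappa(\q)=0$ is equivalent to $(\pi_*M')_{\q'}=0$. This condition passes from $\q$ to every $\p\subseteq\q$.

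Call the sets $\supp\cone(a)$ and $\supp Z_{a|b}(X)$ \emph{elementary}. Suppose that every elementary set which contains $\calP$ contains $\calP'$. If $\calP=\calP_\p$, the Schur functors force $\calP'=\calP_\q$, and the cones force $\p\subseteq\q$. If $\calP=\calP_{m|n}$, the cones force $\calP'=\calP_{\p_{m-n}}$ or $\calP'=\calP_{m+j|n+j}$ with $j\in\Z$, and $Z_{m-1|n}(X)$ forces $j\geq0$. So $\calP'\subseteq\calP$ is one of the listed inclusions. Since supports are closed, there are no further inclusions.

(3) Let $\calP\in\supp C$. If $\calP'\notin\supp C$, then $\calP'$ is not a specialization of $\calP$. By the last paragraph some elementary set contains $\calP$ but not $\calP'$. Supports are open and closed in the constructible topology, which is compact. So a finite intersection of elementary sets contains $\calP$ and lies in $\supp C$, and finitely many such intersections cover $\supp C$. The statement on ideals follows, since a thick tensor ideal is determined by the union of the supports of its objects.
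\end{proof}

\begin{example} The support of $\cone(t_1)$ consists of the $\p$ containing $t_1$ and of all points $(m|n)$. So $t_1$ is killed by every fibre functor of $\calA$ although it is not nilpotent. By corollary \ref{nilpotence}, the higher dimensions of a Schur finite object are nilpotent.
\end{example}

\begin{cor}\label{deligne} Let $\delta\in\Z$. The nonzero proper thick tensor ideals of $K^b(\uRep(GL_\delta))$ are the ideals
\[ \{C\ |\ F_{m|n}(C)\text{ is exact}\}=\langle Z_{m|n}(st)\rangle,\qquad m-n=\delta. \]
They are prime and form a decreasing chain with intersection zero. If $F_{m|n}(C)$ is exact, then $C$ is homotopy equivalent to a complex all of whose terms are killed by $F_{m|n}$.
\end{cor}

\begin{proof} By the uniqueness in lemma \ref{functors}(2) we have $\omega_{m|n}=\omega\circ F_{m|n}$. So the left hand side is the kernel of $\omega_{m|n}$, and these kernels form a chain by lemma \ref{functors}(3). Every nonzero ideal contains a Schur functor of $st$ by proposition \ref{generic}(3). Hence the chain has intersection zero, and by theorem \ref{points} it contains every nonzero prime. As every ideal is an intersection of primes, there are no other nonzero proper ideals. The primes which contain $Z_{m|n}(st)$ are those of rank at most $(m|n)$, which gives the displayed equality.

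The complexes in the last sentence form a thick tensor ideal, because $\uRep(GL_\delta)$ is a Krull--Schmidt category. This ideal contains $Z_{m|n}(st)$.
\end{proof}

\section{Projective mixed tensors}\label{sec:layers}

{\it Layers}. For $W\in\calA$ let $\Gamma_W\to\one\to L_W$ be the triangle in $\Ind\calA$ in which $\Gamma_W$ lies in the localizing ideal generated by $W$, and $L_W\otimes W=0$ \cite{BF11}. Fix $(m|n)$ and put
\[ \delta=m-n,\qquad Z=Z_{m|n}(X),\qquad Y=Y_{m|n}(X),\qquad g_{m|n}=\Gamma_Y\otimes L_Z. \]
Note that $\supp Y\smallsetminus\supp Z=\{\calP_{m|n}\}$. We call $\calA_{m|n}=g_{m|n}\otimes\Ind\calA$ the \emph{layer} at $(m|n)$. It is the localizing ideal generated by $Y$ in
\[ L_Z\otimes\Ind\calA=\Ind(\calA/\langle Z\rangle). \]
It is symmetric monoidal with unit $g_{m|n}$. The functor $g_{m|n}\otimes-$ exhibits it as the quotient of $\Ind\calA$ by the localizing ideal generated by $Z$ and $L_Y$.

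Let $F:\Ind\calA\to D(\calR)$ be the tensor functor with $F(X)=V$. It kills $Z$. Since $F(Y)\neq0$ and $F(L_Y)\otimes F(Y)=0$, it kills $L_Y$. So it induces a symmetric monoidal functor on the layer.

{\it Frames}. Let $M,M'$ be dualizable objects in a category $\calE$ as in theorem \ref{main1}. The algebra $\Sym(M\otimes M'^\vee)$ carries the universal morphism from $M$ to $M'$. By localizing away from its cone we obtain a commutative algebra $\Isom(M,M')$. Algebra maps from it to $A$ are the same as equivalences of $A$-modules $M\otimes A\simeq M'\otimes A$. This construction commutes with tensor functors.

We write $E=E_{m|n}$, and we denote right adjoints by a lower star.

\begin{lem}\label{counit} The counit $FF_*(\calO)\to\calO$ is an equivalence.
\end{lem}

\begin{proof} Let $B=\Isom(X,E)\in\Ind\calA$. A tensor functor out of $\Mod_B(\Ind\calA)$ is a dualizable object together with an equivalence to $E$, and the space of these is contractible. So $\Mod_B(\Ind\calA)\simeq\Mod_\Q$, and under this equivalence $-\otimes B$ is the functor $\omega F$. Hence
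\[ B=(\omega F)_*(\Q)=F_*(\calO). \]
The counit is thus the algebra map $F(B)=\Isom(V,E)\to\calO$ which classifies the canonical equivalence $V\otimes\calO\simeq E\otimes\calO$. This equivalence is given by the matrix coefficients of $V$.

We apply the conservative functor $\omega$. The source becomes $\Isom(E,E)$. In a graded commutative ring, finitely many elements of odd degree generate a nilpotent ideal. So an endomorphism of $E\otimes A$ is invertible if and only if its two diagonal blocks are. Therefore $\Isom(E,E)$ is the free graded commutative algebra on the entries of a generic matrix, with the determinants of the diagonal blocks inverted. This is the coordinate ring $\pi_*\omega(\calO)$ of $G$, and our map identifies the two generic matrices.
\end{proof}

\begin{thm}\label{layer} The functor $F$ induces a symmetric monoidal equivalence
\[ \calA_{m|n}\simeq D(\calR_{m|n}). \]
\end{thm}

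\begin{proof} Let $\calY$ be the full subcategory of $\calA/\langle Z\rangle$ on the objects $Y\otimes X^{r,s}$. These are compact generators of $\calA_{m|n}$. Let $\calY'$ be the full subcategory of $D(\calR)$ on their images. The images are projective, and by section \ref{sec:repr} they are compact generators of $D(\calR)$. So $F$ is the extension of scalars from $\calY$-modules to $\calY'$-modules, and it suffices to show that $\calY\to\calY'$ is fully faithful. Let $R$ be the restriction of scalars. It is right adjoint to $F$ on the layer, so $R=\Gamma_Y\otimes F_*$.

\smallskip
\emph{Step 1. The mapping spectra of $\calY$ are connective, and the functor $\pi_0\calY/(t_0-\delta)\to\calY'$ is fully faithful.} The mapping spectra in $\calA$ between summands of the $X^{r,s}$ are connective, and $\langle Z\rangle$ is the thick subcategory generated by the summands $Z\otimes X^{r,s}$. A mapping spectrum in the quotient is the cofibre of the composition map from the bar construction on these objects to the mapping spectrum in $\calA$ \cite{Dr04}. So it is connective. Its $\pi_0$ is the space of diagrams over $\Q[t_0]$, modulo the morphisms which factor through sums of objects $Z\otimes X^{r,s}$. After setting $t_0=\delta$, the claim is theorem \ref{fundamental}.

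\smallskip
\emph{Step 2. A power of $t_0-\delta$ vanishes on all objects of $\calY$.} A fibre functor of $\calA/\langle Z\rangle$ which does not kill $Y$ gives $X$ the rank $(m|n)$, so it kills $t_0-\delta$. By corollary \ref{nilpotence} some power of $t_0-\delta$ vanishes on $Y$. The same power vanishes on every $Y\otimes X^{r,s}$.

\smallskip
\emph{Step 3. For $S\in\calY$ and $P=F(S)$ the counit $FR(P)\to P$ is an equivalence.} As $S$ is dualizable, we have $F_*(P\otimes\calO)=S\otimes F_*(\calO)$, and this object already lies in the layer. So the counit at $P\otimes\calO$ is the tensor product of $P$ with the equivalence of lemma \ref{counit}. It remains to see that $P$ is a retract of $P\otimes\calO$.

The unit $P\to P\otimes\calO=\omega_*\omega(P)$ becomes a split monomorphism under $\omega$. So the map from its fibre to $P$ is zero on homology. Since $P$ is injective, this map is zero, and the unit splits.

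\smallskip
\emph{Step 4.} Let $S\in\calY$, and let $M$ be the cofibre of the unit $S\to RF(S)$. By step 3 and the triangle identity we have $F(M)=0$. The $\calY$-module $S$ is connective by step 1, and $RF(S)$ is discrete because the objects of $\calY'$ are projective. So $M$ is connective. Suppose that $M\neq0$, and let $i$ be minimal with $\pi_iM\neq0$. By step 1,
\[ 0=\pi_iF(M)=\pi_iM\otimes_{\pi_0\calY}\calY'=\pi_iM/(t_0-\delta)\pi_iM. \]
By step 2 this forces $\pi_iM=0$, a contradiction. So $S\simeq RF(S)$, which means that $\calY\to\calY'$ is fully faithful.
\end{proof}

\begin{cor}\label{universal} Theorem \ref{main1} holds.
\end{cor}

\begin{proof} By theorem \ref{layer}, the tensor functors $D(\calR_{m|n})\to\calE$ are the tensor functors $\phi:\Ind\calA\to\calE$ which kill $Z$ and $L_Y$. If $\phi(Y)\otimes-$ is conservative, then $\phi(L_Y)=0$ because $L_Y\otimes Y=0$. Conversely, if $\phi(L_Y)=0$, then $\one=\phi(\Gamma_Y)$ lies in the localizing ideal generated by $\phi(Y)$. So $\phi(Y)\otimes-$ is conservative.
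\end{proof}

\section{Schur finite categories}

For a partition $\lambda$ let $\Pi(\lambda)$ be the finite set of pairs $(a|b)$ with $\lambda_{a+1}>b$. By theorem \ref{spectrum} it is the complement of $\supp S_\lambda X$ in $\Spc\calA$. A finite direct sum of Schur finite objects is Schur finite, so the next theorem implies theorem \ref{main2}(2).

\begin{thm}\label{structure} Let $\calC$ be a 2-ring generated by an object $M$ with $S_\lambda M=0$. Then $\Ind\calC$ has a finite filtration by localizing ideals, generated by tensor products of Schur functors of $M$, whose subquotients $\calC_{a|b}$ are indexed by $\Pi(\lambda)$. There are symmetric monoidal equivalences
\[ \calC_{a|b}\simeq\Mod_{A_{a|b}}(D(\calR_{a|b})),\qquad M\mapsto V\otimes A_{a|b}, \]
where $A_{a|b}$ is a commutative algebra in $D(\calR_{a|b})$ with underlying $E_\infty$-ring $\omega(A_{a|b})=H(\Isom(M,E_{a|b}))$.
\end{thm}

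\begin{proof} Let $\phi:\Ind\calA\to\Ind\calC$ be the tensor functor with $\phi(X)=M$. It preserves compact objects and its image generates. So its right adjoint is conservative, preserves colimits and satisfies the projection formula. By \cite[Proposition 5.29]{MNN17} we get $\Ind\calC\simeq\Mod_A(\Ind\calA)$ with $A=\phi_*(\one)$.

Enumerate $\Pi(\lambda)$ as $x_1,\ldots,x_l$ so that $a+b$ is weakly increasing, and put $W_j=\bigotimes_{i\leq j}Z_{x_i}(X)$. The support of $W_j$ is the complement of $\{x_1,\ldots,x_j\}$. In particular $W_0=\one$, and $W_l\in\langle S_\lambda X\rangle$ is killed by $\phi$. So the localizing ideals generated by the $\phi(W_j)$ form a finite filtration of $\Ind\calC$. Its $j$-th subquotient is cut out by the idempotent $\Gamma_{W_{j-1}}\otimes L_{W_j}$. This idempotent depends only on the set $\supp W_{j-1}\smallsetminus\supp W_j=\{x_j\}$ \cite[Section 7]{BF11}, so it is $g_{x_j}$.

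For $x_j=(a|b)$ the subquotient is therefore the category of modules over $g_{a|b}\otimes A$ in $\calA_{a|b}$. By theorem \ref{layer} this is $\Mod_{F(A)}(D(\calR_{a|b}))$, and we put $A_{a|b}=F(A)$. With $B=\Isom(X,E_{a|b})$ as in lemma \ref{counit},
\[ \omega F(A)=H(A\otimes B)=H(\phi(B))=H(\Isom(M,E_{a|b})). \qedhere \]
\end{proof}

\begin{example} Let $\calC\subseteq D^b(\calR_{1|1})$ be generated by $V$. Since $V$ has dimension $0$, only the layers $(1|1)$ and $(0|0)$ are nonzero. The first is $D(\calR_{1|1})$. The second is the category of modules over the Tate cohomology of $GL(1|1)$, and the Duflo--Serganova functors factor through it. So more than one supergroup is needed in general, even if $\calC$ comes from an abelian tensor category.
\end{example}

\begin{cor}\label{localizing} The localizing tensor ideals of $\Ind(\calA/\langle S_\lambda X\rangle)$ are in bijection with the subsets of $\Pi(\lambda)$. Every smashing ideal is generated by compact objects.
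\end{cor}

\begin{proof} By the finite filtration, a localizing ideal is generated by its intersections with the layers $\calA_{a|b}\simeq D(\calR_{a|b})$. So we have to show that a nonzero $M\in D(\calR_{a|b})$ generates everything as a localizing ideal. Let $P\neq0$ be projective. The homology objects of $M\otimes P$ are projective, so $M\otimes P$ is a nonzero sum of shifts of indecomposable projectives. Each of these generates everything by section \ref{sec:repr}. Thus our category is stratified by its finite Balmer spectrum, and the second statement follows from \cite[Theorem 9.11]{BHS23}.
\end{proof}

\section{Remarks on Deligne's category}

Corollary \ref{deligne} says that $K^b(\uRep(GL_\delta))$ has the same ideals as $\uRep(GL_\delta)$. Its layers, however, are not the derived categories of the supergroups.

\begin{example}\label{exterior} The category $\Ind K^b(\uRep(GL_\delta))$ consists of the modules over $\one\otimes_\Lambda\Q$ in $\Ind\calA$. The endomorphisms of the unit of $D(\calR_{m|n})$ have no homotopy groups in positive degrees, so $\Lambda$ acts on this unit through $\kappa(\p_\delta)=\Q$. By theorem \ref{layer} the layer at $(m|n)$ is therefore the category of modules in $D(\calR_{m|n})$ over
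\[ \Q\otimes_\Lambda\Q=\textstyle\bigwedge(\xi_1,\xi_3,\xi_5,\ldots),\qquad \deg\xi_i=i. \]
Let $S,S'$ be summands of objects $Y_{m|n}(st)\otimes st^{r,s}$. In the Verdier quotient of $K^b(\uRep(GL_\delta))$ by $\langle Z_{m|n}(st)\rangle$ we obtain
\[ \pi_*\map(S,S')\cong\Hom_{GL(m|n)}(F_{m|n}S,F_{m|n}S')\otimes\textstyle\bigwedge(\xi_1,\xi_3,\xi_5,\ldots). \]
So between projective mixed tensors, the higher syzygies of the second fundamental theorem do not depend on $(m|n)$. In $\calA$ they are cancelled by the classes $t_0-\delta,t_1,t_2,\ldots$.
\end{example}

\begin{remark} Theorem \ref{structure} identifies the layers of a Schur finite category, but it does not describe the functors which glue them. Also, corollary \ref{localizing} says nothing about the localizing ideals of $\Ind\calA$ at the points $\calP_\p$. We leave both questions open.
\end{remark}

\end{document}
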